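# The nef cone of the square of a very general curve in positive valence

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fulger and Murayama asked whether, for a very general curve $C$ of large genus $g$, the class $\alpha f_1+(1+\frac{g}{\alpha-1})f_2-\delta$ on $C\times C$ is nef for every $\alpha>1$. We prove that it is. This determines the nef and pseudoeffective cones in the half-space of nonnegative valence, where both are circular.

## 1. Introduction

Write $(x,y)$ for points of a product of two curves. We call the curves $x=\text{const}$ *horizontals*, with class $f_1$, and the curves $y=\text{const}$ *fibres*, with class $f_2$. For a divisor $Z$ put $a(Z)=Z\cdot f_2$ and $b(Z)=Z\cdot f_1$.

Let $C$ be a smooth complex projective curve of genus $g$, and let $\delta$ be the class of the diagonal $\Delta\subset C\times C$. Put
$$[a,b,c]=(a+c)f_1+(b+c)f_2-c\delta,\qquad\text{so that}\qquad [a,b,c]\cdot[a',b',c']=ab'+a'b-2gcc'.$$
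The number $c$ is the *valence*. If $C$ is very general, every divisor class has this form. The classes
$$D_s=[1,gs^2,s]$$
have square zero. Fulger and Murayama [FM, Question 1.3] ask whether $D_s$ is nef for all $s>0$ when $C$ is very general of large genus. Their parameter is $\alpha=1+1/s$. Exchanging the factors exchanges $s$ and $1/(gs)$.

The best previous results are the following.

* On every curve of positive genus, $D_s+(g-1)f_2$ is nef (Vojta [V], Rabindranath [Ra]).
* The answer is yes for $s=1/\sqrt g$ when $g$ is a square (Kouvidakis [K]).
* For $g\ge10$, the case $s=1/\sqrt g$ follows from Nagata's conjecture (Ciliberto–Kouvidakis [CK], Ross [Ro]). That conjecture was proved by OpenAI in 2026 [O]; see Tevelev's account [T].
* The answer is yes for $s=1$ and $s=1/g$ when $g\ge3$ [FM, Theorem 3.8].

To my knowledge, no interval of values of $s$ was known in any genus $g\ge2$. We answer the whole question.

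**Theorem.** *Let $C$ be a very general curve of genus $g\ge160000$. Then $D_s$ is nef for every real $s\ge0$. For $g\ge108$ the same holds whenever neither $s$ nor $1/(gs)$ lies in $(1-2/\sqrt g,\,1)$.*

**Corollary.** *Let $C$ be very general of genus $g\ge160000$.*

1. *For $c\ge0$, the class $[a,b,c]$ is nef if and only if it is pseudoeffective, if and only if $a,b\ge0$ and $ab\ge gc^2$. In particular, no curve of nonnegative valence has negative self-intersection.*
2. *For every $\mathbb Q$-divisor $L$ of degree greater than $1$, the higher conormal bundles $\mathrm{pr}_{2*}\mathcal O(n\,\mathrm{pr}_1^*L-n\Delta)$ are asymptotically semistable: their slope and minimal slope differ by $o(n)$, for $n$ sufficiently divisible.*

*Proof.* A pseudoeffective class has $a,b\ge0$ and $b-2gcs+gas^2\ge0$ for all $s\ge0$. Hence $ab\ge gc^2$. Conversely, a class satisfying these inequalities is a nonnegative combination of $f_2$ and some $D_s$. Part 2 is equivalent to the nefness of $D_{1/(\deg L-1)}$ by [FM, Theorem 3.7]. ∎

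The genus bound is not optimized. We do not determine the cone in negative valence, which is the side containing the diagonal.

**Method.** We degenerate $C$ to a metric graph $G$ and draw a weighted tropical curve in $G\times G$. This reduces nefness to inequalities on a few components of the degenerate surface (Sections 2 and 3). Three different graphs then cover the ranges
$$s\ge1\quad(\S4),\qquad \tfrac1{\sqrt g}\le s\le1-\tfrac2{\sqrt g}\quad(\S5),\qquad \tfrac{199}{200}\le s<1\quad(\S6).$$

Lemmas 1, 3(a) and 8 adapt the main steps of the proof of Nagata's conjecture [O, T]: pass to a normal cone, collide the points, and degenerate to a node to obtain a sheared triangle. Proposition 11 extends the reflection argument of Petrakiev and Dionne–Roth, as used in [LU]. Lemma 5 uses the Thurston–Epstein transversality argument from complex dynamics. We prove the versions that we need.

## 2. Tight configurations

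Let $K$ be the field of Hahn series in $t$ with complex coefficients and real exponents. It is complete and algebraically closed.

Given local coordinates $(x,y)$ on a surface and $\kappa\ge0$, let $v_\kappa$ be the monomial valuation with $v_\kappa(x)=\kappa$ and $v_\kappa(y)=1$. Thus $v_1$ is the multiplicity and $v_0$ is the order along $y=0$. On effective divisors these valuations can only increase under reduction from $K$ to $\mathbb C$. We use the following standard principle throughout.

**(S)** *In an irreducible family, an inequality between valuations and intersection numbers that holds for all effective divisors on one member, possibly defined over $K$, holds on the very general member.*

Indeed, the existence of a divisor of given numerical class with given lower bounds on the valuations is a closed condition, because Hilbert schemes are proper. Only countably many such conditions matter. On $C\times C$ we apply (S) only to classes $[a,b,c]$. If the coefficients of the inequality depend continuously on a parameter, it suffices to treat a countable dense set of values.

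Let $R\to B$ be a $\mathbb P^1$-bundle over a smooth curve, with fibre class $F$. Put $\eta=-\frac12K_{R/B}$, so that $\eta^2=0$ and $\eta\cdot F=1$. On $\mathbb P^1\times B$ we have $\eta=f_1$.

A *hole* at a point of $R$ is a combination
$$\mu=m_1v_{\kappa_1}+m_2v_{\kappa_2},\qquad m_i\ge0,\quad m_1+m_2=1.$$
The coordinate $y$ always comes from $B$. On a product, $x$ comes from the first factor. Define
$$\sigma(\mu)=m_1\kappa_1+m_2\kappa_2,\qquad \gamma(\mu)=m_1m_2|\kappa_1-\kappa_2|,\qquad \operatorname{vol}\mu=\sigma(\mu)-\gamma(\mu).$$
A configuration of holes $\mu_i$ in distinct fibres is *tight* if every effective divisor $Z$ satisfies
$$\sum\mu_i(Z)\le\Big(\eta+\tfrac12\sum\operatorname{vol}\mu_i\cdot F\Big)\cdot Z.\tag{2.1}$$
Unless stated otherwise, $R=\mathbb P^1\times\mathbb P^1$. Adding a hole $v_0$ in a new fibre preserves tightness.

Write $\beta_m=mv_1+(1-m)v_0$, which has volume $m^2$. Holes $\beta_{m_i}$ are tight exactly when the square-zero class $\eta+\frac12\sum m_i^2F-\sum m_iE_i$ is nef on the blow-up. Therefore an elementary transformation at a hole $\beta_m$ replaces it by $\beta_{1-m}$ and preserves tightness.

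On any product of two curves, if $z,z'$ lie on no common horizontal or fibre, then
$$\operatorname{mult}_zZ+\operatorname{mult}_{z'}Z\le a(Z)+b(Z).\tag{2.2}$$
Indeed, $f_1+f_2-E-E'$ is the sum of the strict transforms of the horizontal through $z$ and the fibre through $z'$, and it has degree zero on both. In particular $(v_1,v_1)$ is tight.

**Lemma 1.** *For any hole $\mu$, the configuration $(\mu,v_{\sigma(\mu)},v_{\gamma(\mu)})$ is tight at any three points with distinct $x$-coordinates and distinct $y$-coordinates.*

*Proof.* Take the points to be $(0,0),(\infty,\infty),(1,1)$, and assume $\kappa_1\le\kappa_2$. For a polynomial $P$, with $(i,j)$ running over its exponents, we must show
$$v_\gamma^{(1,1)}(P)\le\max(\sigma i+j)-m_1\min(\kappa_1i+j)-m_2\min(\kappa_2i+j).$$
Both sides are additive on products, and both equal $1$ for $P=y-1$. So assume $P(x,1)\ne0$. Choose exponents $(i_1,j_1)$ and $(i_2,j_2)$ with $i_1$ maximal and $i_2$ minimal. The left side is at most $\gamma\operatorname{ord}_{x=1}P(x,1)\le\gamma(i_1-i_2)$. The right side is at least
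$$m_1(\sigma-\kappa_1)i_1+m_2(\sigma-\kappa_2)i_2=\gamma(i_1-i_2).\qquad∎$$

**Lemma 2 (gluing).** *Let $(\mathcal A,v_\kappa)$ be tight with $v_\kappa$ at $(0,0)$, and let $(\mathcal B,v_\kappa)$ be tight with $v_\kappa$ at $(\infty,\infty)$. Fix $\ell>0$. Over $K$, place the holes of $\mathcal A$ at points reducing to their given positions. Do the same for $\mathcal B$ in the coordinates $(x/t^{\kappa\ell},y/t^\ell)$. Then $(\mathcal A,\mathcal B)$ is tight.*

*The same holds for a finite tree of tight configurations in which neighbours are related in this way, up to constant Möbius changes of $x$ and $y$.*

*Proof.* Let $Z_1,Z_2$ be the reductions of $Z$ in the two coordinate systems. Suppose $x^iy^j$ occurs in the equation of $Z_1$ and $x^{i'}y^{j'}$ in that of $Z_2$. Comparing the valuations of the two coefficients gives $\kappa i'+j'\le\kappa i+j$. Hence
$$v_\kappa^{(0,0)}(Z_1)+v_\kappa^{(\infty,\infty)}(Z_2)\ge b(Z)+\kappa a(Z).$$
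Add (2.1) over the vertices of the tree, and subtract this inequality for each edge. ∎

To *fork* $v_\kappa$ is to replace it by $\sum_l\rho_lv_{\kappa/\rho_l}$. Here the weights $\rho_l>0$ have sum $1$, and the terms are centred at distinct points of one fibre, called the *prongs*. To fork a hole, fork both terms with the same prongs and weights. We assign a forked hole the volume of the original hole. Lemma 2 applies unchanged.

**Lemma 3 (collisions).** *Let $Z$ be effective over $K$, with reduction $\bar Z$.*

*(a) If distinct points $(0,y_l)$ reduce to the origin, then $\sum v_{\kappa_l}^{(0,y_l)}(Z)\le v_{\sum\kappa_l}(\bar Z)$.*

*(b) If distinct points $(x_l,0)$ reduce to the origin, then $\sum\rho_lv_{\kappa/\rho_l}^{(x_l,0)}(Z)\le v_\kappa(\bar Z)$.*

*In particular, forking the holes of a tight configuration gives a configuration that is tight in very general position.*

*Proof.* For (a), write the normalized equation as $\sum x^iP_i(y)$, and choose an index $i$ that computes the right side. Then $v_{\kappa_l}^{(0,y_l)}(Z)\le\kappa_li+\operatorname{ord}_{y_l}P_i$, and $\sum_l\operatorname{ord}_{y_l}P_i\le\operatorname{ord}_0\bar P_i$. For (b), exchange the variables. ∎

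**Lemma 4.** *A configuration $(v_{\kappa_i})$ on any $R$, with all $\kappa_i$ rational, is tight if (2.1) holds for sections.*

*Proof.* Pull back by a Galois cover of $B$ whose ramification makes all the slopes integral. At each resulting hole $v_n$, make the $n$ elementary transformations given by $x'=x/y^n$. We obtain a ruled surface $R'$ with an action of the Galois group.

For the transform $Z'$ of $Z$, the number $\eta_{R'}\cdot Z'$ is the degree of the cover times the right side minus the left side of (2.1). In characteristic zero, $\eta_{R'}$ is nef unless $R'$ has a section of negative square [H, V.2.20–21]. Such a section is unique. It therefore descends to a section violating (2.1). ∎

**Lemma 5.** *Let $\kappa_1,\dots,\kappa_n$ be positive rationals with*
$$\tfrac12\sum\kappa_i\ge\max(n,\kappa_1,\dots,\kappa_n),\qquad\sum\operatorname{dist}(\kappa_i,\mathbb Z)\ge1.$$
*Then $(v_{\kappa_i})$ is tight at very general points $(p_i,p_i)$ of the diagonal.*

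*Proof.* Consider a section $x=\psi(y)$ of degree $d$, and put $m_i=\operatorname{ord}_{p_i}(\psi-p_i)$. By Lemma 4 we need $\sum\min(m_i,\kappa_i)\le d+\frac12\sum\kappa_i$. For constants and for the identity this follows from the first hypothesis. For other $\psi$, since $2\min(m,\kappa)=m+\kappa-|m-\kappa|$, it suffices to show
$$\sum m_i\le2d+1.$$

This is clear for $d=1$. Suppose it fails for some $d\ge2$ at very general points, and discard the indices with $m_i=0$. By generic smoothness, we may assume that every first-order motion $(\dot p_i)$ lifts to some $\dot\psi\in H^0(\psi^*T_{\mathbb P^1})$ with
$$\dot\psi\equiv\dot p_i(1-\psi')\pmod{(y-p_i)^{m_i}}.$$
The bundle $\Omega^1\otimes\psi^*\Omega^1(\sum m_ip_i)$ has nonnegative degree, so it has a nonzero section $w(y)\,dy\,dx$. The residue theorem for $w\dot\psi\,dy$ gives $\operatorname{Res}_{p_i}w\,dy=\operatorname{Res}_{p_i}w\psi'dy$ for every $i$.

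Put $q=w\psi'dy^2$. Both $q$ and $\psi_*q=\psi_*(w\,dy)\,dx$ are integrable quadratic differentials, with at most simple poles, all among the $p_i$. Their polar parts agree, so $\psi_*q=q$. Equality in $\int|\psi_*q|\le\int|q|$ forces the meromorphic function $\psi^*q/q$ to be real, and hence constant.

Let $p$ be a pole of $q$, and let $z$ be a preimage of $p$ of local degree $r$. Then $\operatorname{ord}_zq=r-2$. Away from the $p_i$, the definition of $q$ gives $\operatorname{ord}_zq\ge r-1$. So $z$ is one of the fixed points $p_i$, which means $z=p$. Thus $r=d$ and $d-2=-1$, a contradiction. ∎

## 3. Nef classes from graphs

### Reduction of divisors

Let $C$ be a curve over $K$, and let $G$ be the metric dual graph of a semistable model. Each point $u\in G$ has a residue curve $C_u$ over $\mathbb C$, with one marked point for each direction at $u$. If $u$ is interior to an edge, then $C_u=\mathbb P^1$. Every connected metric graph with arbitrary marked curves at its vertices arises in this way [ABBR, Theorem 3.24].

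For $\xi=(u,u')\in G\times G$ put $S_\xi=C_u\times C_{u'}$. The horizontals and fibres over marked points are called *marked*. Each quadrant of $G\times G$ at $\xi$ determines a point of $S_\xi$ where a marked horizontal meets a marked fibre.

For a divisor $Z$ on $C\times C$, define a divisor $Z_\xi$ on $S_\xi$ in two steps.

1. Reduce $Z$ to the complement of the marked lines, and take the closure.
2. For each component $G'$ of $G\setminus\{u\}$, add $d_{G'}$ times one chosen marked horizontal pointing into $G'$. Here $d_{G'}$ is the degree of the part of $Z|_{C\times\{y\}}$ that retracts to $G'$, for $y$ with general reduction in $C_{u'}$.

The map $Z\mapsto Z_\xi$ is additive and preserves effectivity, and $a(Z_\xi)=a(Z)$.

A nonzero rational function $\Phi$ on $C\times C$ has a valuation $\phi(\xi)$ along $S_\xi$, and a reduction $\Phi_\xi$ defined up to a scalar. We use two standard facts.

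* The function $\phi$ is continuous and piecewise affine. Its derivative at $\xi$ in the direction $(\kappa,1)$ of a quadrant is $v_\kappa(\Phi_\xi)$, taken at the corresponding point. This follows from Laurent expansion on a product of annuli, where $\sum c_{ij}x^iy^j$ has valuation $\min(\operatorname{val}c_{ij}+i\operatorname{val}x+j\operatorname{val}y)$.
* The orders of $\Phi_\xi$ along the marked horizontals pointing into $G'$ add up to the number $d_{G'}$ for $\operatorname{div}\Phi$. This is the slope formula [BPR, Theorem 5.15] applied to $\Phi(\cdot,y)$.

### Tracks

A *track* $T$ is a finite sum of positively weighted segments in $G\times G$. Each segment lies in a product of two edges and has finite speed $\kappa=|dx/dy|$. A segment germ of weight $m$ issuing from $\xi$ gives the functional $mv_\kappa$ on divisors of $S_\xi$. Let $\mu_\xi$ be the sum over all germs at $\xi$.

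Suppose that for each $\xi\in T$ we are given a class $L_\xi$ on $S_\xi$. We require $L_\xi=m(f_1+\kappa f_2)$ at all but finitely many points of a segment of weight $m$ and speed $\kappa$. We also require that $\Lambda_\xi(W)=L_\xi\cdot W-\mu_\xi(W)$ satisfy:

**(P1)** $\Lambda_\xi\ge0$ on effective divisors.

**(P2)** $\Lambda_\xi$ vanishes on marked fibres, and takes equal values on marked horizontals pointing into the same component of $G\setminus\{u\}$.

**Lemma 6.** *The sum $I(Z)=\sum_{\xi\in T}\Lambda_\xi(Z_\xi)$ is finite, is nonnegative for effective $Z$, and depends only on the numerical class of $Z$.*

*Proof.* Nonnegativity is (P1). For $Z=\operatorname{div}\Phi$, condition (P2) and the slope formula give
$$\Lambda_\xi(Z_\xi)=\Lambda_\xi(\operatorname{div}\Phi_\xi)=-\mu_\xi(\Phi_\xi).$$
This is minus the sum of the weighted outgoing slopes of $\phi$ along $T$. It vanishes for almost all $\xi$, and its total is zero.

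The sum is finite for horizontals and fibres, by direct inspection along each segment. Every effective divisor is part of an effective divisor linearly equivalent to a sum of horizontals and fibres. So the sum is always finite, by (P1).

Thus $I$ is a homomorphism on the Picard group. Let $N$ be numerically trivial and $A$ sufficiently ample. Then $A+nN$ is effective for all $n\in\mathbb Z$, so $I(N)=0$. ∎

By (S), the class $D_s$ is therefore nef for the very general curve of genus $g$ as soon as some track gives
$$I(f_2)=1,\qquad I(f_1)=gs^2,\qquad I(\delta)=1+2gs+gs^2.\tag{3.1}$$
We always compute $I(f_1)$ and $I(f_2)$ using a point of $C$ with general reduction on a vertex curve.

### Circulations

Our graphs are joined at cut vertices from three kinds of blocks: bridges, loops, and *bananas*. A banana consists of two vertices joined by $k\ge2$ edges. Give its edges lengths $1/\pi_e$, where $\pi_e>0$ and $\sum\pi_e=1$, and put $\lambda_e=1/(1-\pi_e)$. For a loop put $\lambda_e=1$. In both cases $\sum1/\lambda_e$ is the genus of the block.

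While $y$ runs along an edge $e$ of a loop or banana at unit speed, let a unit mass *circulate with speed $\kappa$*, as follows.

* It traverses $e$ with speed $\kappa$.
* In a banana it returns through the other edges. The portion $\rho_f=\pi_f/(1-\pi_e)$ traverses $f$ with speed $\kappa/\rho_f$.

The portions arrive simultaneously. The mass makes $\kappa/\lambda_e$ laps while $y$ traverses $e$. The graph of this motion, weighted by mass, is a track. Over a bridge $e$ we use the diagonal of $e\times e$ with weight $1$.

Consider a point $\xi=(u,u')$ of such a track with $u'$ interior to $e$. Normalize the mass present to be $1$, and let $\kappa$ be its speed. Then $\mu_\xi$ consists of one $v_\kappa$, possibly forked, on each marked fibre of $C_u\times\mathbb P^1$. If $\kappa>0$, the points involved lie on distinct horizontals. Take $L_\xi=f_1+\kappa f_2$.

Write the equation of an effective divisor as $\sum_{j\le b}P_j(x)y^j$, where the $P_j$ are sections of a line bundle of degree $a$. Any nonzero $P_j$ shows that $\mu_\xi\le j+(b-j)+\kappa a$. This is (P1). Direct evaluation gives (P2) and the following values.

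* $\Lambda_\xi$ is $0$ on marked horizontals pointing into the block of $e$, and $\kappa$ on all other horizontals.
* If $u=u'$, then $\Lambda_\xi(\Delta_\xi)=\kappa+1$ when the mass and $y$ move in opposite directions. It is $|\kappa-1|$ when they move in the same direction.

When tracks are superposed, we add these data with their weights. It remains only to choose $L_\xi$ when $u'$ is a vertex.

We obtain a real number $\nu\ge0$ of laps by averaging. Let $n$ be the random variable with mean $\nu$ supported on $\{\lfloor\nu\rfloor,\lfloor\nu\rfloor+1\}$. Average the circulations of speed $\kappa=\kappa_0+n\lambda_e$, where $\kappa_0$ will be $0$ or $1$. The hole $\mu_e=\mathbb E[v_\kappa]$ then satisfies
$$\mathbb E[n\kappa]=\nu\,\sigma(\mu_e)+\gamma(\mu_e).\tag{3.2}$$
Write $\gamma_e=\gamma(\mu_e)$.

## 4. The range $s\ge1$

Let $s>0$. Let $G$ be a wedge of loops and $r$ bananas at a vertex $u$, of total genus $g$, with all residue curves rational. For each edge take $\nu_e=s/\lambda_e$ and $\kappa=n\lambda_e$. Then $\sigma(\mu_e)=s$ and $\sum\nu_e=gs$.

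When $y$ leaves $u$ along $e$, the mass starts at $u$ and makes $n$ laps in the opposite direction. This produces the following configurations.

* Let $u'$ be the other vertex of a banana, with marked points $p_e\in C_u$ and $q_e\in C_{u'}$. On $S_{(u,u')}$ there is a hole $\mu_e$ at $(p_e,q_e)$ for each edge of that banana.
* On $S_{(u,u)}$, each banana edge $e$ gives a forked $\mu_e$ in the fibre $y=p_e$. Its prongs are at $x=p_f$ for the other edges $f$ of that banana. Each loop with marked points $p,p'$ gives holes $\mu_e$ at $(p,p')$ and $(p',p)$.

**Proposition 7.** *If these configurations are tight, then $D_s$ is nef for the very general curve of genus $g$.*

*Proof.* At these points take $L_\xi=f_1+b_\xi f_2$, where $b_\xi$ is half the total volume of the holes. Then (P1) is tightness. Condition (P2) holds because each prong or unforked hole contributes $s$ to its horizontal. Also $\sum b_\xi=\sum_e(s-\gamma_e)$.

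Clearly $I(f_2)=1$. A mass making $n\ge1$ laps passes through $u$ at $n-1$ intermediate times, and meets $y$ at $n$ intermediate times. A mass with $n=0$ contributes nothing over the interior of the edge. By (3.2),
$$I(f_1)=\sum b_\xi+\sum_e\mathbb E[(n-1)\kappa]=s\sum\nu_e=gs^2.$$
The divisor $\Delta_\xi$ is the diagonal at $(u,u)$, and a marked horizontal of the banana at each $(u,u')$. Since $G$ has $g+r$ edges,
$$I(\delta)=1+\sum b_\xi-rs+\sum_e\mathbb E[n(\kappa+1)]=1+2gs+gs^2.\qquad∎$$

**Proof that $D_s$ is nef for $s\ge1$ and $g\ge108$.** We may assume $s\notin\mathbb Z$. Write $g=3r+j$ with $j\in\{3,4,5\}$ and $r\ge35$. Take $j$ loops and $r$ four-edged bananas with
$$\pi_1=\pi_2=1-\lfloor s\rfloor/s\in(0,\tfrac12),\qquad\pi_3=\pi_4=\tfrac12-\pi_1.$$
Then $\nu_1=\nu_2=\lfloor s\rfloor$, so the holes of a banana have the form $(v_s,v_s,\mu,\mu)$. Let $\mu'$ be the hole of a loop.

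Glue two copies of the configuration of Lemma 1 along $v_{\gamma(\mu)}$. This shows that $(v_s,v_s,\mu,\mu)$ is tight at very general points, which settles the surfaces $S_{(u,u')}$. The same holds with $\mu'$ in place of $\mu$. Gluing these two configurations along $v_s$ shows that $(v_s,v_s,\mu,\mu,\mu',\mu')$ is also tight at very general points.

On $S_{(u,u)}$ the $x$-coordinates and $y$-coordinates of the holes are not independent. To separate them, distribute the marked points of $C_u$ into clusters indexed by $\mathbb Z/r$.

* Put the four points of banana $i$ in the clusters $i,i+1,i+4,i+6$, in that order.
* Let the loops join the clusters $0,7,\dots,7(j-1)$ in a cycle.

The holes in the fibres over one cluster then form one of the two lists above, with forks. The differences of $\{0,1,4,6\}$ are $\pm1,\dots,\pm6$, each occurring once. Each loop joins clusters at distance at least $7$. So all the prongs over a given cluster have their $x$-coordinates in distinct clusters.

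Place the points of cluster $i$ at $q_i+ty_{il}$, with $q_i,y_{il}\in\mathbb C$ very general. In the coordinates $(x,(y-q_i)/t)$, the holes over cluster $i$ reduce to a very general forked configuration. It is tight by Lemma 3. Apply Lemma 2 with $\kappa=0$, using a central configuration consisting of holes $v_0$. By (S), the configuration on $S_{(u,u)}$ is tight for very general marked points, and Proposition 7 applies. ∎

## 5. The range $1/\sqrt g\le s\le1-2/\sqrt g$

For a line bundle $N$ of degree $d$ on a curve, let $R_N$ be its total space together with the section at infinity $\Sigma$. Then $\Sigma^2=-d$ and $\eta=\Sigma+\frac d2F$.

**Lemma 8.** *Consider a one-parameter family of curves $B$ with line bundles $N$ of degree $d\ge0$. Suppose the general curve is smooth, and one curve $B_0$ is irreducible with a single node and geometric genus at least $2$. If $0<m\le1$ and $w=nm^2\ge\max(d,6)$, then $n$ very general holes $\beta_m$ on the very general $R_N$ are tight.*

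*Proof.* We may assume that $m$ is rational. The hole $\mu=mv_n+(1-m)v_0$ has $\sigma=nm$ and $\gamma=\sigma-w$. Choose an integer $J$ with $\gamma<J<\sigma$, and put $w_1=\sigma-J$ and $w_2=J-\gamma$.

*Step 1: the torus.* By Lemmas 1 and 3(a), the configuration consisting of $v_\gamma$ at $(0,0)$, $v_\sigma$ at $(\infty,\infty)$, and $n$ very general holes $\beta_m$ is tight. Substitute $xy^{-J}$ for $x$. For very general $z_1,\dots,z_n\in(\mathbb C^*)^2$ and every nonzero Laurent polynomial $P$, we obtain
$$m\sum\operatorname{mult}_{z_l}P\le\max(w_1i+j)+\max(w_2i-j),\tag{5.1}$$
where $(i,j)$ runs over the exponents of $P$.

*Step 2: the normalization.* Choose a local section $\zeta_0$ of $N$ at the node, with very general jets of sufficiently high order. Let $x$ be an affine fibre coordinate vanishing on $\zeta_0$. Over the normalization of $B_0$, it defines holes $v_{w_1},v_{w_2}$ on the two branches. We claim that they are tight.

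By Lemma 4 it suffices to check sections. The section $\Sigma$ satisfies (2.1) because $w\ge d$. Any other section is a rational section $\zeta$ of $N$ with some number $p$ of poles, and $\eta\cdot\zeta=p+d/2$. Such sections depend on at most $p+h^0$ parameters, where $h^0$ is the largest number of independent sections of a line bundle of degree $d+p$.

The jets of $\zeta_0$ on the two branches are subject only to the agreement of their values. Hence the contact orders $m_i$ of $\zeta$ with $\zeta_0$, truncated at $\lceil w_i\rceil$, satisfy
$$m_1+m_2\le p+h^0+1.$$
If $d+p\ge3$, then $h^0\le d+p-1$ by Riemann–Roch and Clifford's theorem. In that case
$$\sum\min(m_i,w_i)\le\tfrac12(m_1+m_2+w)\le p+\tfrac12(d+w).$$
Otherwise $h^0\le2$, and $m_1+m_2\le p+3\le p+w/2$. This proves the claim.

*Step 3: smoothing.* Write the node as $yy'=t^\ell$, and extend $x$ to the family. Choose $\ell_1+\ell_2=\ell$ with $w_1\ell_1=w_2\ell_2$. Place $n$ points at the positions $z_l$ in the coordinates $(x/t^{w_1\ell_1},y/t^{\ell_1})$.

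Let $Z$ be an effective divisor on the geometric generic fibre. After a finite base change, $Z$ and the points are defined over the base. The total space is a $\mathbb P^1$-bundle over a surface with at most an $A$-singularity. After replacing $Z$ by a multiple, its closure is therefore Cartier. Let $Z_0$ be its restriction to the normalized central fibre.

Expand a local equation of the closure as $\sum c_{ij}x^iy^j$. The function
$$\phi(X,Y)=\min(\operatorname{val}c_{ij}+iX+jY)$$
is concave. Consider the two segments from $(0,0)$ and $(0,\ell)$ to $(w_1\ell_1,\ell_1)$, in the directions $(w_1,1)$ and $(w_2,-1)$. The initial slopes of $\phi$ along them are $v_{w_1}(Z_0)$ and $v_{w_2}(Z_0)$. The final slopes are the two maxima in (5.1), for the initial form $P$ at the common endpoint. Concavity and Steps 1 and 2 give
$$m\sum\operatorname{mult}Z\le v_{w_1}(Z_0)+v_{w_2}(Z_0)\le(\eta+\tfrac w2F)\cdot Z.$$
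Now apply (S). ∎

**Proposition 9.** *If $g\ge64$ and $1/\sqrt g\le s\le1-2/\sqrt g$, then $g$ very general holes $\beta_s$ on the Hirzebruch surface $\mathbb F_1$ are tight.*

*Proof.* First let $s\le\frac12$. Choose a ruled surface $S$ and a very general curve $B\subset S$ as follows.

* If $1/\sqrt g\le s\le\frac14$, take $S=\mathbb F_1$ and let $B$ be the pullback of a plane quartic.
* If $2/\sqrt g\le s\le\frac12$, take either $S=\mathbb F_0$ with a bisection of bidegree $(2,4)$, or $S=\mathbb F_1$ with a plane quintic having a triple point at the blown-up point.

In each case $B$ has genus $3$, satisfies $B^2=16$, and degenerates in its linear system to an irreducible curve with one node. Put $k=B\cdot F\in\{4,2\}$ and $m=ks\le1$. Then $w=gm^2\ge16$, so Lemma 8 applies to $N=\mathcal O_B(B)$.

Blow up $B\times\{0\}$ in $S\times\operatorname{Spec}\mathbb C[[t]]$. The exceptional divisor is $R_N$. Choose $g$ sections meeting it in very general points.

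Let $Z$ be effective on the geometric generic fibre, with multiplicities $n_l$ at these sections. Replacing $Z$ by the sum of its conjugates, we may assume that it is defined over $\mathbb C((t))$. Its closure cuts out an effective divisor of class $Z-jB$ on $S$, for some $j\ge0$. Hence $j\le(Z\cdot F)/k$. On $R_N$ it cuts out a divisor $Z_1$ with $Z_1\cdot F=j$ and $Z_1\cdot\Sigma=Z\cdot B-16j$. Lemma 8 gives
$$ks\sum n_l\le Z\cdot B+\tfrac{w-16}2\,j\le k\big(\eta+\tfrac{gs^2}2F\big)\cdot Z,$$
where we used $\eta=B/k-8F/k^2$ on $S$. This proves tightness on $S$. For $g\ge64$ the two cases cover $1/\sqrt g\le s\le\frac12$.

If $s>\frac12$, apply the second case to $1-s$ on $\mathbb F_\varepsilon$, where $\varepsilon\in\{0,1\}$ and $\varepsilon+g$ is odd. Elementary transformations at all $g$ points give tight holes $\beta_s$ on $\mathbb F_1$. ∎

**Proof that $D_s$ is nef in this range.** One more elementary transformation shows that $g$ holes $\beta_s$ and one hole $v_1$ are tight at very general points of $\mathbb P^1\times\mathbb P^1$. For very general $p_i,q_i$, glue two copies along $v_1$, with the holes $\beta_s$ at $(1/q_i,p_i)$ and $(1/p_i,q_i)$ respectively.

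Lemma 2 gives tight holes at $(1/q_i,p_i)$ and $(t/p_i,tq_i)$. The substitution $x\mapsto t/x$ turns these into the symmetric pairs $(tq_i,p_i)$ and $(p_i,tq_i)$. For $s<1$ the hole of a loop is $\beta_s$. So (S) and Proposition 7 apply to a wedge of $g$ loops. ∎

## 6. The range $199/200\le s<1$

We first prove an inequality in bounded genus, by degenerating to a hyperelliptic curve. We then join many such curves in a chain.

Fix $h\in\{39,41\}$ and $l\in\{1,2\}$, and put $r=36+l$. A *decoration* of a curve of genus $h$ consists of $18$ pairs $\{p,p'\}$ and $l$ single points $q$. It defines $r$ points $z_j=(x_j,y_j)$ on the square of the curve: the $36$ points $(p,p'),(p',p)$, and the $l$ points $(q,q)$. In Propositions 10 and 11, the classes $D_s$ are formed in genus $h$.

**Proposition 10.** *Let $H$ be a very general decorated hyperelliptic curve of genus $h$, and let $\sigma\ge85$. Every effective divisor $Z$ of class $[a,b,c]$ on $H\times H$ satisfies*
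$$\sum\operatorname{mult}_{z_j}Z\le\big(D_{-\sigma}+\tfrac r2f_2\big)\cdot Z.$$

*Proof.* We may assume that $\sigma$ is rational and $2h\sigma\notin\mathbb Z$.

*Step 1: the graph.* Put $k=h+1$ and $\bar\nu=h(\sigma-1)/k$. For $e<k$ choose $\nu_e\in[\bar\nu,\bar\nu+1)$, lying in $\mathbb Z+\frac12$ for $e\le5$ and in $\mathbb Z$ otherwise. Define $\nu_k$ by $\sum\nu_e=h(\sigma-1)$. It is not an integer.

Put $\pi_e=1-\nu_e/(\sigma-1)$, so that $\sum\pi_e=1$. Since $\sigma-1\ge2k$, we have $0<\pi_e\le1/k$ for $e<k$, and $0<\pi_k<\frac34$. In particular all $\nu_e>1$.

Take the banana with these parameters and with vertices $u,u'$. Let both vertex curves be $\mathbb P^1$, with the same very general marked points $p_e$. It is realized over $K$ by the hyperelliptic curve
$$W^2=\prod_e\big((Y-p_e)^2-t^{1/\pi_e}\big).$$
Over $e$, let the mass start together with $y$ and circulate in the same direction with speed $\kappa=1+n\lambda_e$, where $\mathbb E[n]=\nu_e$. It also ends together with $y$.

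On each of $S_{(u,u)}$ and $S_{(u',u')}$ we obtain holes $\mu_e$ at $(p_e,p_e)$, with $\sigma(\mu_e)=\sigma$. All but six of them equal $v_\sigma$. The six exceptions have $0<\gamma_e\le\lambda_e/4<1$, and five of them have $\frac14<\gamma_e<\frac12$.

*Step 2: six auxiliary holes.* We claim that the holes $\mu_e$ are tight when taken together with up to two very general diagonal holes $v_1$ and six holes $v_1$ at very general points.

Start with a configuration on the diagonal. It consists of $k-12$ holes $v_\sigma$, a hole $v_{1+\gamma_e}$ for each exceptional $e$, and the diagonal holes $v_1$. It is tight by Lemma 5.

For each exceptional $e$, translate the hole $v_{1+\gamma}$ along the diagonal to the origin, where $\gamma=\gamma_e$. Attach the following two configurations in succession.

* In the coordinates $(x/t^{1-\gamma^2},y/t^{1-\gamma})$, put $v_{1+\gamma}$, $v_\gamma$, $v_1$ at $(\infty,\infty)$, $(0,0)$, $(0,1)$. If $P_i(y)$ is a nonzero coefficient of $x^i$ in an equation of bidegree $(a,b)$, the three valuations are at most
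$$(1+\gamma)(a-i)+b-\deg P_i,\qquad\gamma i+\operatorname{ord}_0P_i,\qquad i+\operatorname{ord}_1P_i.$$
Their sum is at most $b+(1+\gamma)a$, so this configuration is tight.
* In the coordinates $(x/t,y/t)$, put $v_\gamma$, $\mu_e$, $v_\sigma$ at $(\infty,\infty)$, $(0,0)$, $(1,1)$. This is tight by Lemma 1.

The two successive rescalings have slopes $1+\gamma$ and $\gamma$, so Lemma 2 applies. The new holes $\mu_e$ and $v_\sigma$ lie on the diagonal. By (S), the claim follows.

*Step 3: making the auxiliary holes symmetric.* Let the six auxiliary points be $(c_i,d_i)$. Consider the nine pairs
$$\{c_i,d_i\}\quad(1\le i\le6),\qquad\{c_i+t,\,c_{i+3}+t\}\quad(1\le i\le3).$$
They give $18$ holes $v_1$. Six of these are the auxiliary holes. The others form six couples, lying over $y=c_i$ and $y=c_i+t$. In the coordinates $(x,(y-c_i)/t)$, each couple reduces to a tight configuration by (2.2). By Lemma 2 with $\kappa=0$ and (S), Step 2 remains true with nine very general symmetric pairs in place of the six auxiliary holes.

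*Step 4: the functional.* Specialize nine pairs of the decoration to each vertex curve, and the single points to $C_u$. Put $b_0=\frac12\sum(\sigma-\gamma_e)$. At the two vertex points take $L_\xi=f_1+(b_0+r_\xi/2)f_2$, where $r_\xi$ is the number of points $z_j$ reducing to $S_\xi$.

Condition (P2) is immediate. Step 3 gives (P1), and more precisely $I(Z)\ge\sum\operatorname{mult}_{z_j}Z$. At intermediate times the mass passes through $u$ exactly $n$ times, and overtakes $y$ exactly $n-1$ times. So $I(f_2)=1$, and (3.2) gives
$$I(f_1)-\tfrac r2=2b_0-\sigma+\sum_e\mathbb E[n\kappa]=h\sigma^2,$$
$$I(\delta)-\tfrac r2=2(1+b_0-k)+\sum_e\mathbb E[(n-1)(\kappa-1)]=1-2h\sigma+h\sigma^2.$$
Thus on classes $[a,b,c]$, the functional $I$ is intersection with $D_{-\sigma}+\frac r2f_2$. Apply (S). ∎

**Proposition 11.** *Let $C$ be a very general decorated curve of genus $h$, and let $\frac{199}{200}\le s<1$. Put $s_j=s$ at the $36$ paired points and $s_j=1$ at the others. Every effective divisor $Z$ on $C\times C$ satisfies*
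$$\sum s_j\operatorname{mult}_{z_j}Z\le\big(D_s+(18s^2+\tfrac l2)f_2\big)\cdot Z.$$

*Proof.* Put $\theta=1-s$ and $A=h-1-\frac r2\ge\frac{19}{39}h$. By the intermediate value theorem, choose $\epsilon\in(0,1)$ with
$$\frac{h\theta^2}\epsilon=A+\frac{18\theta^2}{1-\epsilon}.\tag{6.1}$$
Put $\sigma=\theta/\epsilon-1$ and $m_j=(s_j-\epsilon)/(1-\epsilon)$. Then $\sigma\ge A/(h\theta)-1>85$. At the paired points $m_j$ has a common value in $(\frac12,1)$, and at the others $m_j=1$.

*Step 1: a tight ruled surface.* Let $H$ be a very general decorated hyperelliptic curve, with double cover $Y\colon H\to\mathbb P^1$ and involution $\iota$. We claim that holes $\beta_{m_j}$ at very general points $q_j$ of the fibres over the $y_j$ are tight on $\mathbb P^1\times H$.

To see this, specialize the $l$ holes $v_1$ to one horizontal and make elementary transformations at them. The result is a surface $R_N$ with $\deg N=l$. Lemma 8 applies to the remaining $36$ holes, using a one-nodal degeneration of hyperelliptic curves.

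Rational functions of degree $(h-1)/2$ can take $h\ge r$ general prescribed values. So the $q_j$ lie on the graph $\Sigma$ of $\psi\circ Y$ for such a function $\psi$. We have $\eta=\Sigma-(h-1)F$.

*Step 2: realizing this surface in a degeneration.* The complement of $\Sigma$ is a torsor under $Y^*\mathcal O(1-h)\cong T_H$. Its class $\tau$ lies in $Y^*H^1(\mathbb P^1,\mathcal O(1-h))$. This is an eigenspace of $\iota$ on $H^1(H,T_H)$, of dimension $h-2$. The invariant eigenspace has dimension $2h-1$, so $\iota^*\tau=-\tau$.

Choose a deformation $\mathcal C$ of the decorated curve $H$ over $\mathbb C[[t]]$, whose underlying deformation of $H$ has Kodaira–Spencer class $\tau$. In the relative square of $\mathcal C$, blow up the graph $\Gamma\subset H\times H$ of $\iota$. The class of $\Gamma$ is $[1,1,1]$.

The exceptional divisor $R$ is ruled over $H$ by $y$. The part of $R$ outside $H\times H$ is the torsor of local first-order lifts of $\Gamma$. Its class is $\pm(\tau-\iota^*\tau)=\pm2\tau$. Therefore $R\cong\mathbb P^1\times H$, and $R$ meets $H\times H$ along $\Sigma$.

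Let $Z$ be effective of class $[a,b,c]$ on the geometric generic fibre, with multiplicities $n_j$ at the $z_j$. As in Proposition 9, we may assume that it is defined over $\mathbb C((t))$. Let $\rho$ be the multiplicity of its closure along $\Gamma$. The strict transform cuts out two effective divisors.

* On $H\times H$ it cuts out $Z'\equiv Z-\rho\Gamma$. Since $z_j\notin\Gamma$, we have $\operatorname{mult}_{z_j}Z'\ge n_j$.
* On $R$ it cuts out $Z_1$, with $Z_1\cdot F=\rho$ and $Z_1\cdot\Sigma=Z'\cdot\Gamma$.

*Step 3: multiplicities on $R$.* We show that
$$\operatorname{mult}_{q_j}Z_1\ge n_j+\rho-a.\tag{6.2}$$
Near $(\iota y_j,y_j)$ choose coordinates $z,y,t$ with $\Gamma=\{z=t=0\}$. Take $y$ to come from the second factor and to vanish along the section $y_j$. Expand the equation of the closure of $Z$ in monomials $z^iy^pt^q$.

Then $\rho=\min(i+q)$. Local coordinates on $R$ at $q_j$ are $t/z$ and $y$. So there is a monomial in the equation with $i+q=\rho$ and
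$$\operatorname{mult}_{q_j}Z_1=q+p=\rho+p-i.$$

Now reduce $Z$ in the coordinates $(x,y/t)$. This gives an effective divisor $Z_2$ on $H\times\mathbb P^1$, taken without the fibre at infinity. It has $a(Z_2)=a$, and its multiplicity at $(x_j,0)$ is at least $n_j$.

Near $x=\iota y_j$, the equation of $Z_2$ consists of the monomials $z^{i'}y^{p'}t^{q'}$ that minimize $p'+q'$. Its multiplicity at $(\iota y_j,\infty)$ is therefore $i'+b(Z_2)-p'$ for one of them. By (2.2), $p'-i'\ge n_j-a$. Finally, the inequalities $i+q\le i'+q'$ and $p'+q'\le p+q$ give $p-i\ge p'-i'$. This proves (6.2).

*Step 4: adding the inequalities.* Proposition 10 applied to $Z'$ gives
$$\sum n_j\le\big(D_{-\sigma}+\tfrac r2f_2\big)\cdot Z-\rho\big(h(\sigma+1)^2-A\big).$$
Step 1 applied to $Z_1$, together with (6.2), gives
$$\sum m_jn_j\le\Big(\Gamma+\sum m_jf_2\Big)\cdot Z+\rho\Big(A+\tfrac12\sum(1-m_j)^2\Big).$$
Multiply these by $\epsilon$ and $1-\epsilon$ respectively, and add. Since $\frac12\sum(1-m_j)^2=18\theta^2/(1-\epsilon)^2$, the coefficient of $\rho$ vanishes by (6.1). We obtain $\sum s_jn_j\le[1,b',s]\cdot Z$, where
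$$b'=\epsilon\big(h\sigma^2+\tfrac r2\big)+(1-\epsilon)\Big(1+\sum m_j\Big)=\frac{h\theta^2}\epsilon+\epsilon A+1+r-2(h+18)\theta.$$
Multiplying (6.1) by $1-\epsilon$ gives $h\theta^2/\epsilon+\epsilon A=A+(h+18)\theta^2$. Hence $b'=(h+18)s^2+\frac l2$, and (S) finishes the proof. ∎

**Proof that $D_s$ is nef for $\frac{199}{200}\le s<1$ and $g\ge160000$.** Since $57$ and $59$ are coprime and $g>57\cdot59$, we can write
$$g=\sum_{u=1}^V(h_u+18),\qquad h_u\in\{39,41\},\quad V\ge2.$$
Let $G$ be a path with $V$ vertices and $18$ loops at each vertex. At $u$ put a very general curve of genus $h_u$. Its marked points form a decoration, where $l_u\in\{1,2\}$ is the number of bridges at $u$. Thus $\sum l_u=2(V-1)$.

Over the loops use the track of Section 4, whose holes are $\beta_s$. Over the bridges use the diagonal, whose holes are $v_1$. At $(u,u)$ take
$$L_\xi=[1,h_us^2,s]+(18s^2+l_u/2)f_2.$$
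Condition (P2) is immediate. Condition (P1) is clear for fibres, and for all other irreducible curves it is Proposition 11.

We have $I(f_2)=1$. A horizontal specializing to one vertex curve gives, at every other vertex, the marked horizontal of a bridge. Hence
$$I(f_1)=\sum_u\big((h_u+18)s^2+\tfrac{l_u}2\big)-(V-1)=gs^2.$$
The interior of each loop contributes $2s$ to $I(\delta)$, and the interior of each bridge contributes $0$. Hence
$$I(\delta)=\sum_u\big(1+2h_us+(h_u+18)s^2-\tfrac{l_u}2\big)+36Vs=1+2gs+gs^2.$$
This is (3.1). ∎

## 7. Proof of the Theorem

The class $D_0=f_1$ is nef, and by symmetry we may assume $s\ge1/\sqrt g$. For $g\ge108$, Sections 4 and 5 cover every such $s$ outside $(1-2/\sqrt g,\,1)$. For $g\ge160000$ we have $2/\sqrt g\le1/200$, so Section 6 covers that interval.

A very general curve satisfies these conclusions simultaneously for a countable dense set of values of $s$. The nef cone is closed, so it satisfies them for all $s$ in the stated ranges. ∎
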